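\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Prob}{Prob}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ha}{\mathcal{H}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{main}{Main Theorem}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\begin{document}
\title{On the length of laws for symmetric groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A law for a group $G$ is a non-trivial word in two letters that evaluates to the identity at every pair of elements of $G$. Let $\alpha(n)$ be the length of the shortest law for $\Sym(n)$.

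The best upper bound in the literature, due to Kozma and Thom, is quasipolynomial, and a polynomial bound was not known even under Babai's conjecture on diameters. We prove unconditionally that
\[\alpha(n)\le n^{O(1)}.\]
This answers a question of Bradford and Thom, and shows that the divisibility function of a free group grows at least like a power. The main step is a polynomial bound on the diameter of $\Sym(n)$ and $\Alt(n)$ with respect to every generating set that contains an element of order greater than a fixed power of $n$.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Groups and their laws}
Let $F_2$ be the free group on $\mathsf a,\mathsf b$, and write $|w|$ for the length of $w\in F_2$. We say that $w$ {\em vanishes} at a pair $(g,h)$ of elements of a group $G$ if $w(g,h)=e$. A {\em law} for $G$ is a non-trivial word that vanishes at every pair. Put
\[\alpha(n)=\min\{|w| : w \text{ is a law for } \Sym(n)\}.\]

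Laws measure how hard it is to detect an element of a free group in a finite action. For $w\ne e$, let $D(w)$ be the least index of a subgroup of $F_2$ that does not contain $w$. Then $w$ is a law for $\Sym(n)$ exactly when $D(w)>n$. The {\em divisibility function} $D$ has been studied in \cite{Bus09}, \cite{BM11} and \cite{KT16}, among other places.

Buskin \cite{Bus09} proved that $\alpha(n)\ge 2n-O(1)$. Beker, Mili\'cevi\'c and Mrazovi\'c \cite{BMM26} recently raised this to $\frac52n-O(1)$. In the other direction, Kozma and Thom \cite{KT16} deduced from the diameter bound of Helfgott and Seress \cite{HS14} that
\begin{equation}\label{eq:KT}
\alpha(n)\le \exp\left(O((\log n)^4\log\log n)\right).
\end{equation}
Under Babai's conjecture \cite{BS92}, which predicts that all connected Cayley graphs of $\Alt(n)$ have diameter $n^{O(1)}$, they obtained $\alpha(n)\le n^{O(\log\log n)}$. The following problem has remained open, with or without that conjecture.

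\begin{problem}[Bradford and Thom {\cite[Problem 4.2]{BT19}}]\label{prob}
Does $\Sym(n)$ satisfy a law of length $n^{O(1)}$?
\end{problem}

\subsection{Statement of results}
We show that the answer is yes.

\begin{main}
There is an absolute constant $C$ such that $\Sym(n)$ satisfies a law of length at most $n^C$ for every $n\ge1$.
\end{main}

Thus $\log\alpha(n)$ has the same order of magnitude as $\log n$. In terms of free groups, the result reads as follows; the upper bound is Buskin's.

\begin{cor}
There is an absolute constant $c>0$ such that, for all $\ell\ge1$,
\[\ell^{c}\le \max_{0<|w|\le \ell}D(w)\le \ell/2+2.\]
\end{cor}

We do not prove Babai's conjecture for $\Alt(n)$; see \cite{EMST26} for its present state. We do not need to. If $g$ has order $\ell\le n^{O(1)}$, then the short word $\mathsf a^\ell$ already vanishes at $(g,h)$. It is therefore enough to prove the conjecture when some generator has large order. Write $\diam(G,X)$ for the diameter of the Cayley graph of $G$ with respect to $X\cup X^{-1}$.

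\begin{thm}\label{thm:diam}
There is an absolute constant $C$ such that the following holds. Let $X$ generate $G=\Alt(n)$ or $\Sym(n)$. If $X$ contains an element of order greater than $n^C$, then $\diam(G,X)\le n^C$.
\end{thm}

Theorem \ref{thm:diam} does not depend on the Classification of Finite Simple Groups. The Main Theorem does, through Theorem \ref{thm:LS} below. We make no attempt to compute the constants. As in \cite{KT16}, the law is found by a random choice and is not explicit.

\subsection{General approach}
The guiding idea is that of Helfgott and Seress \cite{HS14}. Counting arguments about permutation groups remain valid for slowly growing sets of permutations. Probabilistic arguments remain valid too, since a random word can replace a uniformly random element as long as we follow only a few points.

To get a polynomial bound in this way, we must be economical. A fresh random walk multiplies lengths by a power of $n$, so we can afford only boundedly many nested walks. On the other hand, we can afford $O(\log n)$ steps that each multiply lengths by a constant. We therefore carry a good probability measure along from step to step. In the main iteration, each step increases by a constant factor either the logarithm of the size of our set or the number of points on which our measure looks uniform.

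\subsection{Relation to previous work}
From \cite{HS14} we take the orbit-stabilizer principle for sets, the use of random walks (which goes back to \cite{BBS04}), and the creation of elements of a pointwise stabilizer by conjugation. The end of \S\ref{sec:large} follows the creation step of \cite[\S6]{HS14} closely. Proposition \ref{prop:decode} and Lemma \ref{lem:entropy} take the place of Babai's splitting lemma \cite{Bab82} and of its version for sets \cite[\S5]{HS14}. As in \cite{HS14}, the aim of the whole argument is to reach the following theorem.

\begin{thm}[Babai, Beals and Seress \cite{BBS04}]\label{thm:BBS}
If a generating set $X$ of $G=\Alt(n)$ or $\Sym(n)$ contains an element $g\neq e$ moving at most $n/4$ points, then $\diam(G,X)=O(n^8)$.
\end{thm}

The passage from diameters to laws, by random words, commutators and induction over block systems, is due to Kozma and Thom \cite{KT16}. We only weight the commutators differently, so as not to lose a factor $\log\log n$ in the exponent. The other primitive groups are handled by the following result.

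\begin{thm}[Liebeck and Saxl \cite{LS91}]\label{thm:LS}
Let $G$ be primitive of degree $d$, and suppose that some $g\neq e$ in $G$ moves fewer than $d/3$ points. Then $\Alt(m)^r\le G\le\Sym(m)\wr\Sym(r)$ for some $m\ge5$ and $r\ge1$, acting on $r$-tuples of $k$-subsets of an $m$-set. In particular $d=\binom mk^r$.
\end{thm}

Several other ideas are borrowed. Proposition \ref{prop:decode} is modelled on list decoding in the manner of Goldreich and Levin \cite{GL89}, and ends with the Johnson bound. Section \ref{sec:fixed} is a quantitative relative of Jordan's arguments on multiple transitivity \cite[\S7.4]{DM96}. Lemma \ref{lem:smooth} was suggested by work on sharp thresholds under symmetry \cite{BK97}, \cite{AS23}. Conditioning on random coordinates to remove correlations, as in Lemma \ref{lem:entropy}, is the pinning method of \cite{Mon08} and \cite{RT12}.

\subsection{Outline}
Let $w\in X$ have large order, and let $A$ be a ball in the Cayley graph with $|A^8|\le|A|^{1+\varepsilon}$. A suitable power of $w$ fixes a long cycle of $w$, but still has other long cycles. These other cycles limit the number of ways in which two conjugates can coincide. We conclude that $A^5$ has nearly $|A|$ elements with at least $n^\eta$ fixed points each. This is the {\em creation} step (\S\ref{subs:create}).

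Suppose also that $A$ carries a measure that is uniform on $k$-tuples. The obstruction to uniformity on slightly longer tuples is a function $f$ that correlates with its translate $gf$ for many $g\in A$. We show that such a $g$ can be recovered, with a little extra information, even after it has been multiplied by an unknown element of a large set $K$ supplied by the creation step. This is the {\em decoding} step (\S\ref{subs:decode}). If there were many such $g$, there would be too many products to fit into $A^8$. Hence $k$ can be increased by a constant factor. We continue until $k$ is a power of $n$, so that $|A|\ge\exp(n^c)$.

Decoding can fail, but only if a short non-identity element fixes $n^{1-\eta}$ points. In that case (\S\ref{sec:fixed}) we build a chain of about $\log n$ subgroups, each fixing many points that the previous one moves. These points serve as {\em storage}: half of a tuple is kept there while the other half is moved. Each subgroup in the chain doubles the length of the tuples we control, and again we obtain $\exp(n^c)$ short elements.

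In \S\ref{sec:large} we show that a set of that size grows by a fixed power at bounded cost, until an element of small support appears. Theorem \ref{thm:diam} and the Main Theorem are deduced in \S\ref{sec:main}.

\section{Notation}
Let $\Omega=\{1,\dots,n\}$. Permutations act on the right, and $x^g$ is the image of $x$. Tuples carry a bar, and $\Gamma^{(m)}$ is the set of $m$-tuples of distinct elements of a set $\Gamma$. For $A\subseteq\Sym(n)$ we put $\bar x^A=\{\bar x^g:g\in A\}$, and we write $A_{(S)}$ for the set of elements of $A$ that fix $S\subseteq\Omega$ pointwise. The number of points at which $g$ and $g'$ agree is $\agr(g,g')$.

We call $A$ {\em symmetric} if $A=A^{-1}$ and $e\in A$. The set of products of $\lfloor k\rfloor$ elements of $A$ is $A^k$. We say that $A$ {\em has large supports} if each $g\ne e$ in $A$ moves more than $n/4$ points.

Measures are probability measures. A measure is symmetric if it is invariant under inversion. We write $H(\cdot)$ for Shannon entropy, and $\|L\|_{HS}^2$ for the sum of the squares of the entries of a matrix $L$.

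In \S\S\ref{sec:prelim}--\ref{sec:large}, $X$ denotes a symmetric generating set of $\Alt(n)$ or $\Sym(n)$, and $n$ is assumed to be large in terms of all fixed parameters. The notations $f\ll g$ and $f=O(g)$ are synonymous.

\section{Preliminaries on orbits, functions and random walks}\label{sec:prelim}
\subsection{Orbits and stabilizers}
Let $A$ be symmetric, let $B\subseteq\Sym(n)$, and let $\bar s$ list the elements of $S$. The orbit-stabilizer theorem for sets \cite[Lem.~3.1]{HS14} states that
\begin{equation}\label{eq:os}
|(A^2)_{(S)}|\ge |A|/|\bar s^A|,\qquad |BA|\ge|B_{(S)}|\,|\bar s^A|.
\end{equation}
Similarly, if $K$ fixes $S$ pointwise, then for every tuple $\bar z$,
\begin{equation}\label{eq:chain}
|(\bar s,\bar z)^{KA}|\ge|\bar s^A|\,|\bar z^K|.
\end{equation}
Indeed, choose one element of $A$ for each image of $\bar s$ and one element of $K$ for each image of $\bar z$. Their products give distinct images of $(\bar s,\bar z)$.

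\subsection{Harmonic functions}
For real functions on $\Omega^m$ we put $\langle f,f'\rangle=\E_{\bar x\in\Omega^m}f(\bar x)f'(\bar x)$ and $(gf)(\bar x)=f(\bar x^g)$. For a measure $\nu$ we put $\nu f=\E_{g\sim\nu}\,gf$.

Let $\Gamma\subseteq\Omega$ have size $N\ge2m$. Let $\Ha_m(\Gamma)$ be the space of functions that are supported on $\Gamma^{(m)}$ and sum to zero in each variable, and let $\Ha_m=\Ha_m(\Omega)$. We use the following standard facts (see \cite{JK81}). The irreducible constituents of the $\Sym(\Gamma)$-module $\Ha_m(\Gamma)$ are those whose partition $\lambda$ has $\lambda_1=N-m$. Each has dimension at least $\binom{N-m}{m}$. Every non-trivial constituent of the space of all functions on $\Omega^m$ occurs in one of $\Ha_1,\dots,\Ha_m$.

\subsection{Uniform measures}
A measure $\nu$ on $\Sym(n)$ is {\em $k$-uniform} if $\|\nu f\|\le n^{-11k}\|f\|$ for all $f\in\Ha_i$, $1\le i\le k$. A function on $\Sym(n)$ has {\em degree at most $k$} if it is a linear combination of indicators of events $\bar x^g=\bar z$ with $\bar x,\bar z\in\Omega^k$.

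Let $U$ be the uniform measure on $\Sym(n)$. The dimensions of the distinct constituents of the functions on $\Omega^k$ add up to at most $n^k$. Hence, by Plancherel and Cauchy--Schwarz,
\begin{equation}\label{eq:fool}
|\E_\nu F-\E_UF|\le n^{-10k}\,(\E_UF^2)^{1/2}
\end{equation}
whenever $\nu$ is $k$-uniform and $F$ has degree at most $k$.

\begin{lem}[{\cite[Lem.~4.2]{HS14}}]\label{lem:walk}
Let $k$ be fixed, and let $Y\subseteq\Sym(n)$ be symmetric. Suppose that $\langle Y\rangle$ is $k$-transitive on an orbit $\Gamma$. Then there is a symmetric measure on $Y^{n^{O(k)}}$ that takes each element of $\Gamma^{(k)}$ to each element of $\Gamma^{(k)}$ with probability $(1+O(n^{-20k}))/|\Gamma^{(k)}|$.
\end{lem}

In particular, $X^{n^{O(k)}}$ supports a symmetric $k$-uniform measure.

\section{Elements of large order}\label{sec:order}
Fix $0<\eta<1/10$. Our goal in this section is the following dichotomy.

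\begin{prop}\label{prop:order}
There is a constant $C=C(\eta)$ with the following property. If $X$ contains an element of order greater than $n^C$, then either some $g\ne e$ in $X^{n^C}$ fixes at least $n^{1-\eta}$ points, or $|X^{n^C}|\ge\exp(n^{1/C})$.
\end{prop}

\subsection{Creation}\label{subs:create}
We have no control over the centralizer of a power of $w$. For this reason we conjugate a whole coset of a pointwise stabilizer, rather than a single element.

\begin{lem}\label{lem:create}
Let $A$ be symmetric and let $t\ge1$. Suppose that $w,w^2,\dots,w^{n^t}$ lie in $A$, and that each fixes fewer than $n^{1-\eta}$ points. Let $Y$ be the set of elements of $A^5$ with at least $n^\eta$ fixed points. Then
\[|Y|\ge \frac{|A|^{2-1/t}}{n^t\,|A^3|}.\]
\end{lem}
\begin{proof}
Put $y_0=w$, and define $y_1,\dots,y_t$ as follows. The element $y_{i-1}$ has a cycle of some length $\ell_i\ge n^\eta$, since otherwise $y_{i-1}^\ell$ would fix at least $n^{1-\eta}$ points for some $\ell<n^\eta$. Choose a point $x_i$ on that cycle, and let $y_i=y_{i-1}^{\ell_i}\in A$.

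Let $S_i$ be the union of the cycles of $y_i$ through $x_1,\dots,x_t$, so that $S_0\supseteq\dots\supseteq S_t$. Let $N_i$ be the number of distinct restrictions of elements of $A$ to $S_i$. Then $|A|\ge N_0\ge\dots\ge N_t\ge1$, and so $N_{i-1}\le|A|^{1/t}N_i$ for some $i\geq1$.

Consider the elements $y=g^{-1}uy_ig$ with $g\in A$ and $u\in(A^2)_{(S_{i-1})}$. Since $uy_i$ agrees with $y_i$ on $S_{i-1}$, it fixes each point of the cycle of $y_{i-1}$ through $x_i$. Hence $y\in Y$. By \eqref{eq:os}, there are at least $|A|^2/N_{i-1}$ pairs $(g,u)$.

For $x\in S_i$ we have $(x^g)^y=(x^{y_i})^g$. Thus $y$ and $x_1^g,\dots,x_t^g$ determine the restriction of $g$ to $S_i$. This leaves at most $|(A^2)_{(S_i)}|\le|A^3|/N_i$ choices for $g$, and then $u$ is determined. So each $y$ comes from at most $n^t|A^3|/N_i$ pairs.
\end{proof}

The {\em mean agreement} of a set $K$ is the average of $\agr(u,u')$ over $(u,u')\in K\times K$.

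\begin{lem}\label{lem:pin}
Let $B\subseteq\Sym(n)$ and $m\ge1$. Suppose that at least $n^{-\eta m/2}|B|^2$ pairs in $B\times B$ agree on at least $n^\eta$ points. Then some $K\subseteq B$ with $|K|\ge n^{-m}|B|$ has mean agreement at least $n^{\eta/2}-1$.
\end{lem}
\begin{proof}
Let $M_i=\sum_{u,u'\in B}\agr(u,u')^i$, with $M_0=|B|^2$. Then $M_m\ge n^{\eta m/2}M_0$, so $M_{i+1}\ge n^{\eta/2}M_i$ for some $i<m$. For $\bar x,\bar z\in\Omega^i$, consider the class $K=\{u\in B:\bar x^u=\bar z\}$, and let $a(K)$ be its mean agreement. Summing over $\bar x$ and $\bar z$,
\[\sum|K|=n^i|B|,\qquad \sum|K|^2=M_i,\qquad \sum|K|^2a(K)=M_{i+1}.\]
Cauchy--Schwarz gives $M_i\ge M_0$. The classes with $|K|<n^{-i-1}|B|$ contribute at most $M_0$ to the last sum. So the other classes contribute at least $(n^{\eta/2}-1)M_i$, and one of them is as required.
\end{proof}

\subsection{Decoding}\label{subs:decode}
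If $K$ has large mean agreement, then knowing that $u\in K$ tells us a little about $z^u$ for many points $z$. Thus $u^{-1}bg$ gives a blurred picture of $g$, in a position chosen by $b$. We shall see that this picture is enough to identify $g$, provided that $g$ roughly preserves a function that has been smoothed by a $k$-uniform measure.

\begin{prop}\label{prop:decode}
There is a constant $0<c<\eta/100$, depending only on $\eta$, such that the following holds. Let $1/c\le k\le n^{c^2}$, $j=\lfloor ck\rfloor$ and $k<m\le k+j$. Let $A$ be a symmetric set that supports a symmetric $k$-uniform measure $\nu$. Assume that distinct elements of $A$ agree on at most $n^{1-\eta}$ points. Let $f=\nu f_0$, where $f_0\in\Ha_m$ has norm $1$, and let
\[\mathcal D=\{g\in A:|\langle f,gf\rangle|\ge n^{-j}\}.\]
Then every $K\subseteq\Sym(n)$ of mean agreement at least $n^{\eta/3}$ satisfies
\[|\mathcal D|\,|K|\le n^{4k}\,|K^{-1}A^2|.\]
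\end{prop}
\begin{proof}
Put $p=\lfloor k/4\rfloor$ and $q=\lfloor\eta p/100\rfloor$. The constants in $O(j)$ below are absolute. By taking $c$ small, we make $\eta q$ larger than any given multiple of $j$. Note that $k^k\le n^j$.

\smallskip
{\em Step 1: two properties of $f$.} The measure $\nu$ takes a given element of $\Omega^{(m)}$ to another with probability at most $2n^{-k}$. Since $f(\bar x)^2\le\E_{b\sim\nu} f_0(\bar x^b)^2$, it follows that
\begin{equation}\label{eq:flat}
\max|f|\le n^j.
\end{equation}
Next, divide the variables in any way into groups $\bar x,\bar a,\bar z$ of sizes $q,m-2q,q$. We claim that, for all $\bar a$ and all functions $\psi,\psi'$ on $\Omega^q$ of norm at most $1$,
\begin{equation}\label{eq:iso}
|\E_{\bar x,\bar z}\,f(\bar x,\bar a,\bar z)\psi(\bar x)\psi'(\bar z)|^2\le n^{-q+O(j)}.
\end{equation}
We may assume that $\bar a$ has distinct entries. Projecting $\psi$ and $\psi'$ to $\Ha_q(\Omega\setminus\bar a)$ does not change the left side, so we may assume that they lie in that space. The left side is $\langle f_0,\nu\Phi\rangle^2$ for $\Phi=n^{m-2q}\,\psi\otimes1_{\bar a}\otimes\psi'$. It is therefore at most
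\[\|\nu\Phi\|^2=n^{m-2q}\,\E_{b\sim\nu*\nu}\,1[\bar a^b=\bar a]\,\langle\psi,b\psi\rangle\langle\psi',b\psi'\rangle.\]
By Cauchy--Schwarz, it suffices to bound this when $\psi=\psi'$. We may then weaken $\bar a^b=\bar a$ to the condition that $b$ fix the first $k-2q$ entries of $\bar a$. The resulting function of $b$ has degree at most $k$, so by \eqref{eq:fool} we may take $b$ uniform. The condition then has probability at most $2n^{2q-k}$. Given the condition, Schur orthogonality bounds the mean of $\langle\psi,b\psi\rangle^2$ by $\binom{n-k}{q}^{-1}\le n^{-q+O(j)}$. This proves \eqref{eq:iso}.

\smallskip
{\em Step 2: the blurred picture.} Let $P(z,y)$ be the proportion of $u\in K$ with $z^u=y$. Then $T=\|P\|_{HS}^2$ is the mean agreement of $K$. For $u\in K$, let $L(z,z')=P(z,(z')^u)$ and $\tau=\tr L$. The mean of $\tau$ over $K$ is $T$, and $\tau\le n$. So at least $|K|/n$ elements $u$ satisfy $\tau\ge T/2$. We call them {\em good}.

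Fix a good $u$ and an element $g\in\mathcal D$. Choose $\bar a\in\Omega^{m-p-q}$ and a permutation $\sigma$ of $p$ coordinates so as to maximize
\[|\E_{\bar x\in\Omega^q,\,\bar z\in\Omega^p}\,f(\bar x,\bar a,\bar z)f(\bar x^g,\bar a^g,\sigma\bar z^g)|.\]
The maximum is at least $n^{-j}$. Put $f_1(\bar x,\bar z)=f(\bar x,\bar a,\bar z)$ and $f_2(\bar x,\bar z)=f(\bar x,\bar a^g,\sigma\bar z^g)$. For $b\in\Sym(n)$, define a function on $\Omega^q\times\Omega^q$ by
\[M_b(\bar x,\bar x')=\sum_{\bar z,\bar z'\in\Omega^p}f_1(\bar x,\bar z^b)\,f_2(\bar x',(\bar z')^b)\prod_{i=1}^pL(z_i,z_i').\]
The substitution $y_i=(z_i')^u$ shows that
\begin{equation}\label{eq:data}
M_b\text{ is determined by }b,\ \bar a,\ \bar a^g,\ \sigma\text{ and }u^{-1}bg.
\end{equation}
We will prove that, for $b\sim\nu$,
\begin{equation}\label{eq:moments}
|\E_b\E_{\bar x}M_b(\bar x,\bar x^g)|\ge\tfrac12\tau^pn^{-j},\qquad
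\E_b\|M_b\|^2\le\tau^{2p}n^{-q+O(j)}.
\end{equation}

\smallskip
{\em Step 3: the two moments.} Both quantities are means of functions of $b$ of degree at most $4p\le k$ and size at most $n^{2p+4j}$. By \eqref{eq:fool}, we may take $b$ uniform. Each quantity is then a sum, over $2p$ or $4p$ variables in $\Omega$, of a product of entries of $L$ times the mean of a function $\Psi$ at the images of the variables under $b$. In both cases $\Psi$ sums to zero in each variable.

The {\em pattern} of an assignment of values is the partition $\pi$ of the variables according to equality. Let $W_\pi$ be the sum of the products of entries of $L$ over all assignments with pattern $\pi$. Let $\Psi_\pi$ be the mean of $\Psi$ over the same assignments. Our quantity is $\sum_\pi W_\pi\Psi_\pi$.

View $\pi$ as a directed multigraph whose vertices are its parts, with one edge for each factor $L$. Then $W_\pi$ is at most a product over components, in which
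\begin{equation}\label{eq:weights}
\begin{gathered}
\text{an isolated loop contributes $\tau$, a tree contributes $n$,}\\
\text{and any other component contributes $2\tau$.}
\end{gathered}
\end{equation}
To see this, drop the condition that different parts take different values. Since $L$ is doubly stochastic, we may delete edges and sum out leaves until one vertex or one cycle remains. A cycle contributes $\tau$ if it is a loop, and at most $\|L\|_{HS}^2=T\le2\tau$ otherwise. Note that a component of the third kind has at least two edges.

Suppose that some variable forms a part of $\pi$ by itself. Summing over that variable gives $\Psi_\pi=-(n-|\pi|+1)^{-1}\sum_{\pi'}\Psi_{\pi'}$, where $\pi'$ runs over the ways of merging it into another part. Hence
\begin{equation}\label{eq:merge}
|\Psi_\pi|\le\frac{2k}{n}\max_{\pi'}|\Psi_{\pi'}|.
\end{equation}

For the first moment, $\Psi=\E_{\bar x}f_1(\bar x,\bar z)f_2(\bar x^g,\bar z')$. This vanishes unless each of $\bar z,\bar z'$ has distinct entries, so only disjoint unions of directed paths and cycles matter. Let $\pi_0$ consist of $p$ isolated loops. Then $|\Psi_{\pi_0}|\ge n^{-j}$, and
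\[W_{\pi_0}\ge(\tau-p)^p=(1-o(1))\tau^p,\]
because $k^2=o(\sqrt\tau)$. If $\pi$ has no paths, then $|\Psi_\pi|\le|\Psi_{\pi_0}|$ by the choice of $\sigma$. If it has $d$ paths, then $|\Psi_\pi|\le(2k/n)^d|\Psi_{\pi_0}|$ by \eqref{eq:merge} and induction. By \eqref{eq:weights}, a pattern with $s$ edges that are not loops therefore contributes at most $\tau^{p-s}(2\tau)^{s/2}|\Psi_{\pi_0}|$. There are at most $p^{2s}$ such patterns. The total over $s\ge1$ is $o(\tau^p)|\Psi_{\pi_0}|$, and the first estimate follows.

For the second moment, $\Psi=G_1(\bar z,\bar y)G_2(\bar z',\bar y')$, where $G_i(\bar z,\bar y)=\E_{\bar x}f_i(\bar x,\bar z)f_i(\bar x,\bar y)$. Let $\pi$ have $s$ edges other than isolated loops, and $d\le s$ trees. Every tree has two leaves, so we can apply \eqref{eq:merge} $d$ times. With \eqref{eq:weights}, this gives
\[W_\pi|\Psi_\pi|\le\tau^{2p}\,(2/\tau)^{s/2}\,n^{O(j)}\,|\Psi_{\pi'}|\]
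for some $\pi'$ obtained from $\pi$ by $d$ mergers. If $s\ge p/4$, then $(2/\tau)^{s/2}\le n^{-q}$, while $|\Psi_{\pi'}|\le n^{4j}$ by \eqref{eq:flat}.

If $s<p/4$, then at least $p-s-d\ge q$ of the pairs $\{z_i,z_i'\}$ are parts of $\pi'$. Select $q$ of them, and fix the values of all other parts. The selected values have density at most $2$ with respect to the uniform measure on $\Omega^q$. By \eqref{eq:flat} and \eqref{eq:iso}, the means of $G_1^2$ and $G_2^2$ are at most $n^{-q+O(j)}$. Hence $|\Psi_{\pi'}|\le n^{-q+O(j)}$. There are at most $k^k\le n^j$ patterns, so the second estimate in \eqref{eq:moments} follows.

\smallskip
{\em Step 4: counting.} Let $I_g$ be the indicator function of $\{(\bar x,\bar x^g):\bar x\in\Omega^q\}$. The cosine of the angle between $M_b$ and $I_g$ is
\[\kappa_b=\frac{\E_{\bar x}M_b(\bar x,\bar x^g)}{n^{q/2}\|M_b\|},\]
with $\kappa_b=0$ if $M_b=0$. By \eqref{eq:moments} and Cauchy--Schwarz, $\E_b\kappa_b^2\ge2n^{-C_1j}$ for an absolute constant $C_1$. So $\kappa_b^2\ge n^{-C_1j}$ with probability at least $n^{-C_1j}$. Fix a $b\in A$ for which this inequality holds for at least $n^{-C_1j-1}|\mathcal D||K|$ pairs $(g,u)$.

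For distinct $g,g'\in A$, the cosine between $I_g$ and $I_{g'}$ is $(\agr(g,g')/n)^q\le n^{-\eta q}$. Suppose that $R$ of the functions $I_g$ have squared cosine at least $n^{-C_1j}$ with a given non-zero function. Bounding the norm of their Gram matrix gives $Rn^{-C_1j}\le1+Rn^{-\eta q}$, and so $R\le2n^{C_1j}$.

By \eqref{eq:data}, the data $\bar a$, $\bar a^g$, $\sigma$ and $u^{-1}bg$ thus leave at most $2n^{C_1j}$ possibilities for the pair $(g,u)$. Therefore
\[n^{-C_1j-1}|\mathcal D||K|\le n^{2m}\,p!\,|K^{-1}A^2|\cdot2n^{C_1j},\]
which implies the statement when $c$ is small.
\end{proof}

\subsection{Iteration}
\begin{proof}[Proof of Proposition \ref{prop:order}]
Let $t=\lceil1000/\eta\rceil$ and $\varepsilon=1/t$. Let $c$ be as in Proposition \ref{prop:decode}, and put $k_0=2t^2+\lceil1/c\rceil$. Let $w\in X$ have order greater than $n^t$. By Lemma \ref{lem:walk}, some $A_0=X^{n^{O(1)}}$ contains $w,\dots,w^{n^t}$ and supports a symmetric $k_0$-uniform measure.

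Let $A\supseteq A_0$ be a power of $X$ that supports a symmetric $k$-uniform measure $\nu$, where $k_0\le k\le n^{c^2}$. Assume that no $g\ne e$ in $A^2$ fixes $n^{1-\eta}$ points or more. Put $j=\lfloor ck\rfloor$. We claim that
\begin{enumerate}
\item[(a)] $|A^8|\ge|A|^{1+\varepsilon}$, or
\item[(b)] $A^{O(1/c)}$ supports a symmetric $(k+j)$-uniform measure.
\end{enumerate}

Suppose that (a) fails, and write $|A|=n^h$. As $A$ takes any element of $\Omega^{(k)}$ to any other, $h\ge k/2\ge t^2$. Lemma \ref{lem:create} now gives $|Y|\ge|A|^{1-3\varepsilon}$. Counting the $k$-tuples fixed by elements of $Y$, and using \eqref{eq:os}, we find that
\[|Y|\,(n^\eta/2)^k\le\sum_{\bar x\in\Omega^{(k)}}|(A^5)_{(\bar x)}|\le|A^6|.\]
Hence $k\le5\varepsilon h/\eta\le h/200$.

Let $B=A^6$. The pairs $(ya,a)$ with $y\in Y$ and $a\in A$ agree on at least $n^\eta$ points, and there are at least $|A|^{-5\varepsilon}|B|^2$ of them. By Lemma \ref{lem:pin}, some $K\subseteq A^6$ with $|K|\ge n^{-\lceil h/100\rceil}|A|$ has mean agreement at least $n^{\eta/3}$. For every $f$ as in Proposition \ref{prop:decode}, we obtain
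\[|\mathcal D|\le n^{4k}|A^8|/|K|\le|A|^{1/2}.\]
Let $\mu$ be uniform on $A$. Since $\langle f_0,\nu\mu\nu f_0\rangle=\E_{g\sim\mu}\langle f,gf\rangle$, the self-adjoint operator $\nu\mu\nu$ has norm at most $n^{-j}+|A|^{-1/2}\le2n^{-j}$ on $\Ha_m$ for $k<m\le k+j$. The same holds for $1\le m\le k$, because $\nu$ is $k$-uniform. So the $\lceil100/c\rceil$th convolution power of $\nu*\mu*\nu$ is $(k+j)$-uniform, and (b) holds.

Apply the claim repeatedly, starting from $A_0$. Each step replaces $A$ by a bounded power. Case (a) occurs $O(\log n)$ times, as $|A|\le n!$. Case (b) occurs $O(\log n)$ times before $k$ exceeds $n^{c^2}$. Thus, within $X^{n^{O(1)}}$, we either meet an element $g\neq e$ with at least $n^{1-\eta}$ fixed points, or reach a set $A$ with $|A|\ge|\Omega^{(k)}|\ge\exp(n^{c^2})$.
\end{proof}

\section{Elements with many fixed points}\label{sec:fixed}
We now deal with the first alternative in Proposition \ref{prop:order}.

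\begin{prop}\label{prop:fixed}
There are absolute constants $0<\eta<1/10$ and $C$ such that the following holds. Suppose that $X$ contains an element $w$ of order greater than $n^2$ and an element $u\ne e$ with at least $n^{1-\eta}$ fixed points. If $X^{n^2}$ has large supports, then $|X^{n^C}|\ge\exp(n^{1/C})$.
\end{prop}

\subsection{A doubly transitive subgroup}
By a {\em random conjugate} of $u$ we mean $b^{-1}ub$, where $b$ is drawn from an $8$-uniform measure on $X^{n^{O(1)}}$.

\begin{lem}\label{lem:hit}
Let $u$ have $\delta n$ fixed points, where $0<\delta\le3/4$. Let $v$ be a random conjugate of $u$.
\begin{enumerate}
\item[(a)] Let $d\in\{1,2\}$, and let $\bar x_1,\dots,\bar x_a\in\Omega^{(d)}$ be pairwise disjoint. Let $Y\subseteq\Omega^{(d)}$ consist of $\rho n^d$ tuples, each disjoint from all $\bar x_i$. Then the probability that no $\bar x_i^v$ lies in $Y$ is $O(1/(a\rho))$.
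\item[(b)] For $F\subseteq\Omega$, the probability that $v$ fixes fewer than $\delta|F|/2$ points of $F$ is $O(1/(\delta|F|))$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{eq:fool}, $v$ contains $l\le4$ given arrows $x\mapsto z$, with $2l$ distinct endpoints, with probability $(1+O(1/n))((1-\delta)/n)^l$. So the number $Z$ of indices $i$ with $\bar x_i^v\in Y$ satisfies $\E Z\gg a\rho$ and $\E Z^2\le\E Z+(1+O(1/n))(\E Z)^2$. Chebyshev's inequality gives (a). In (b), the number of fixed points in $F$ has mean $(1+o(1))\delta|F|$ and variance $O(\delta|F|)$.
\end{proof}

Each conjugate of $u$ that we adjoin to a group reduces the number of its fixed points by a factor of about $\delta$. It also raises the size of a typical orbit to a power. The second effect is much faster than the first.

\begin{lem}\label{lem:jordan}
There is an absolute constant $0<c_0<1/2$ such that, if $\eta$ is small enough, the hypotheses of Proposition \ref{prop:fixed} imply the following. Some subgroup $H$, generated by elements of $X^{n^{O(1)}}$, fixes at least $n^{1/3}$ points and is $2$-transitive on an orbit $\Gamma$ with $|\Omega\setminus\Gamma|\le n^{1-c_0}$.
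\end{lem}
\begin{proof}
There are at most $\sqrt{2n}$ different cycle lengths in $w$. So some $y=w^\ell$ with $\ell\le n$ has $\delta_0n$ fixed points, where $\delta_0\ge(2n)^{-1/2}$. Suppose that more than $\delta_0^{1/4}n$ points lie on cycles of $y$ of length at most $\delta_0^{-1/4}$. Then a power of $y$ with exponent at most $\delta_0^{-1/4}$ has more than $\delta_0^{1/2}n$ fixed points. We replace $y$ by this power, update $\delta_0$, and repeat for as long as possible. The exponents used multiply to at most $(2n)^{1/4}$. So the final $y$ lies in $X^{n^2}$ and is not the identity.

If $y$ has more fixed points than $u$, replace $u$ by $y$. Now $u$ has $\delta n$ fixed points, where $n^{-\eta}\le\delta\le3/4$, and all but $\delta^{1/4}n$ points lie on cycles of $y$ longer than $\delta^{-1/4}$.

We adjoin independent random conjugates of $u$ to $\langle y\rangle$ in four stages. Each choice will succeed with probability bounded away from $0$, and will involve $O(\log n)$ conjugates. By Lemma \ref{lem:hit}(b), we may also require that each new generator keep a proportion at least $\delta/2$ of the common fixed points, as long as at least $n^{1/3}$ of them remain. We check this last condition at the end.

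\smallskip
{\em Stage 1.} Let $s_0=\max(\lceil\delta^{-1/4}\rceil,C_1)$, where $C_1$ is a large absolute integer. We arrange that all but $2n/s_0$ points lie in orbits of size at least $s_0$. If $s_0>C_1$, this is already so. Otherwise boundedly many conjugates suffice, since each takes a given point to a new point with probability at least $1/5$.

\smallskip
{\em Stage 2.} Suppose that at least $n/2$ points lie in orbits of size at least $s$, where $s^{3/2}\le n/100$. Cut these orbits into cells of size $s$, discarding the remainders. There are $M\ge n/(4s)\ge25\sqrt s$ cells. Fix a cell $O$, and adjoin a random conjugate $v$. Independently, let $Y$ be the union of $\lfloor M/(4\sqrt s)\rfloor$ other cells chosen at random.

If the new orbit of $O$ has fewer than $s^{3/2}$ points, then it meets fewer than $\sqrt s$ cells, and so it misses $Y$ with probability at least $1/2$. However, $O^v$ misses $Y$ with probability $O(s^{-1/2})$, by Lemma \ref{lem:hit}(a). Hence the new orbit of $O$ has size at least $s^{3/2}$ with probability $1-O(s^{-1/2})$. By Markov's inequality, we can pass from $s$ to $s^{3/2}$ while losing $O(n/\sqrt s)$ points.

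After $O(1+\log(\log n/\log s_0))$ such steps, all but $\beta_0n$ points lie in orbits of size at least $n/200$, where $\beta_0=O(s_0^{-1/2})$. By Lemma \ref{lem:hit}(a), one more conjugate joins these orbits into one. If $C_1$ is large, then $\beta_0\le\min(1/100,\delta^{1/16})$.

\smallskip
{\em Stage 3.} A random conjugate fails to take a given outside point into the large orbit with probability at most $\delta+\beta_0+O(1/n)$. This is at most $(\delta/2)^{200c_0}$ for some absolute $c_0>0$. Write $\delta/2=n^{-\xi}$, and adjoin $\lceil1/(100\xi)\rceil$ conjugates. By Markov's inequality, we obtain a group $J$ with an orbit $\Gamma_0$ that misses at most $n^{1-c_0}$ points.

\smallskip
{\em Stage 4.} Adjoin a conjugate that takes some fixed point $x_0$ of $J$ into $\Gamma_0$. Let $J_1$ be the new group and $\Gamma_1$ its large orbit. The stabilizer of $x_0\in\Gamma_1$ contains $J$, so $J_1$ has an orbit $Y$ of size $(1-o(1))n^2$ on $\Gamma_1^{(2)}$.

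There are at most $n$ orbits of $J_1$ on $\Gamma_1^{(2)}$. Each is a regular directed graph, and so contains $\lfloor n/100\rfloor$ disjoint pairs. By Lemma \ref{lem:hit}(a), two further conjugates fail to join a given orbit to $Y$ with probability $O(n^{-2})$. We thus obtain a group $H$ for which $\Gamma_1^{(2)}$ lies in one orbit. Let $\Gamma$ be the orbit of $H$ containing $\Gamma_1$. Since $|\Gamma_1|>|\Gamma|/2$, averaging over $H$ shows that any two points of $\Gamma$ can be moved into $\Gamma_1$ simultaneously. So $H$ is $2$-transitive on $\Gamma$.

\smallskip
Finally, $\log s_0\gg\xi\log n$, so we have used $1/(100\xi)+O(\log(1/\xi))$ conjugates in all. The number of fixed points never falls below
\[\sqrt{n/2}\cdot n^{-1/100-O(\xi\log(1/\xi))}.\]
As $\xi\le2\eta$, this exceeds $n^{1/3}$ when $\eta$ is small.
\end{proof}

\subsection{Storage}
\begin{proof}[Proof of Proposition \ref{prop:fixed}]
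Let $H$, $\Gamma$ and $c_0$ be as in Lemma \ref{lem:jordan}, and take $\eta\le c_0/10$. Let $u$ have $\delta n$ fixed points. Put $\beta=n^{-c_0}$ and $r=\lfloor(c_0/10)\log n\rfloor$. Let $h\in H\cap X^{n^{O(1)}}$ be the random element given by Lemma \ref{lem:walk} for pairs in $\Gamma$.

We first construct conjugates $u_0,\dots,u_r$ of $u$, and sets $F_0\supseteq\dots\supseteq F_r$ of fixed points of $H$, such that $F_i^{u_i}\subseteq\Gamma$. A random conjugate takes each fixed point of $H$ into $\Gamma$ with probability at least $1/5$. So we can start with $u_0\in X^{n^{O(1)}}$ and $|F_0|=\lfloor n^{c_0/2}\rfloor$. Given $u_i$ and $F_i$, take a fresh copy of $h$ and put
\[u_{i+1}=(u_ih)\,u_i\,(u_ih)^{-1}.\]
Let $S_i$ be the set of $x\in F_i$ such that $u_i$ fixes $x^{u_ih}$, and let $F_{i+1}=F_i\setminus S_i$. Then $u_{i+1}$ fixes $S_i$ pointwise.

The images under $u_ih$ of two points of $F_i$ form an almost uniform element of $\Gamma^{(2)}$. The proportion of $\Gamma$ fixed by $u_i$ lies between $\delta/2$ and $4/5$. By Chebyshev's inequality, with probability $1-O(1/(\delta|F_i|))$,
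\[|S_i|\ge\delta|F_i|/4,\qquad|F_{i+1}|\ge|F_i|/10.\]
A point $x\in F_{i+1}$, with $z=x^{u_ih}$, has $x^{u_{i+1}}\in\Gamma$ unless $z^{u_i}\notin\Gamma$ or $z^{u_ih^{-1}}\in(\Omega\setminus\Gamma)^{u_i}$. For each $x\in F_i$, such a failure has probability $O(\beta)$. Since $|F_i|\beta=o(1)$, some choice of $h$ meets all our requirements.

Our choice of $r$ gives $\delta|F_i|/4\ge n^{c_0/10}\ge2^r$ throughout. Lengths are roughly tripled at each step, so every $u_i$ lies in $X^{n^{O(1)}}$. Put $K_i=\langle H,u_i\rangle$. For $i<r$, we have
\[K_{i+1}\le K_i,\qquad K_{i+1}\text{ fixes }S_i\text{ pointwise},\qquad S_i^{u_i}\subseteq\Gamma,\qquad|S_i|\ge2^r.\]

We now prove the following for $i=r,r-1,\dots,0$, with $\varepsilon_i=2\cdot3^{r-i}\beta$ and suitable lengths $T_i$.
\begin{quote}
For all $\bar x,\bar x'\in\Gamma^{(2^{r-i})}$, there is a random $g\in K_i\cap X^{T_i}$ such that $\bar x^g=\bar x'$ always, and $\Prob(z^g\in E)\le\varepsilon_i$ for every $z\in\Gamma\setminus\bar x$ and every $E\subseteq\Omega$ with $|E|\le\beta n$.
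\end{quote}
For $i=r$, condition $h$ on $x^h=x'$. Here $T_r=n^{O(1)}$.

Assume the statement for $i+1$, and let $k=2^{r-i-1}$. Fix $\bar s\in S_i^{(k)}$ and $\bar t\in\Gamma^{(k)}$. Divide $\bar x$ into halves $\bar x_1,\bar x_2$. Let $g_1\in K_{i+1}$ be the random element taking $\bar x_1$ to $\bar s^{u_i}$. With probability at least $1-k\varepsilon_{i+1}\ge1/2$, the image of $\bar x_2$ under $g_1u_i^{-1}$ lies in $\Gamma$. Condition on this event, and let $g_2\in K_{i+1}$ be the random element taking that image to $\bar t$.

Since $g_2$ fixes $\bar s$, the element $g_1u_i^{-1}g_2$ takes $\bar x$ to $(\bar s,\bar t)$. Any other $z\in\Gamma$ leaves $\Gamma$ under $g_1u_i^{-1}$ with probability at most $2\varepsilon_{i+1}$. It therefore ends in a given set $E$ with probability at most $3\varepsilon_{i+1}=\varepsilon_i$. Now multiply on the right by the inverse of one fixed element of the same form that takes $\bar x'$ to $(\bar s,\bar t)$. This proves the statement for $i$, with $T_i\le4T_{i+1}+n^{O(1)}$.

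Thus $T_0=n^{O(1)}$, and $|X^{T_0}|\ge|\Gamma^{(2^r)}|\ge\exp(n^{c_0/20})$.
\end{proof}

\section{Large sets of generators}\label{sec:large}
Both branches of the argument have led to a set of size $\exp(n^c)$. From here on, no element of large order is needed.

\begin{prop}\label{prop:large}
For every $0<c<1$ there is a constant $C$ such that, if $|X|\ge\exp(n^c)$, then $X^{n^C}$ contains an element $g\ne e$ moving at most $n/4$ points.
\end{prop}

We will use two standard results.

\begin{thm}[Roichman \cite{Roi96}]\label{thm:Roi}
There are absolute constants $\gamma>0$ and $\theta<1$ such that, for $N>4$, every irreducible character $\chi_\lambda$ of $\Sym(N)$ satisfies
\[|\chi_\lambda(u)|/\chi_\lambda(e)\le\max(\lambda_1/N,\ \lambda_1'/N,\ \theta)^{\gamma|\supp(u)|}.\]
Here $\lambda'$ is the conjugate partition, and $\supp(u)$ is the set of points moved by $u$.
\end{thm}

\begin{thm}[Friedman \cite{Fri08}]\label{thm:Fri}
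Fix a large integer $r$. Let $P$ be the average of the adjacency matrices of $r$ independent uniform perfect matchings on $N$ points. With probability $1-O_r(N^{-\tau(r)})$, the norm of $P$ on vectors with sum zero is at most $3/\sqrt r$. Here $\tau(r)\to\infty$ as $r\to\infty$.
\end{thm}

\subsection{Random elements of a stabilizer}
We need well-distributed elements in the stabilizer of a large set $S$, but we cannot pay for a random walk in that stabilizer. Instead we move $S$ by a random $b$, apply an element that fixes a somewhat larger set, and move back. Averaging over the larger set makes the result depend on $b$ almost as a function of low degree.

\begin{lem}\label{lem:smooth}
Let $\nu$ be $(j+2q)$-uniform, and let $m<m'\le n$. For each $m'$-set $S'$, let $u_{S'}$ be a (possibly random) permutation fixing $S'$ pointwise. For an $m$-set $S$, let $v_S=b\,u_{S'}b^{-1}$, where $b\sim\nu$ and $S'$ is a uniform $m'$-set containing $S^b$. Define $v_S^*$ in the same way, but with $b$ uniform in $\Sym(n)$. Put
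\[\Delta(S)=\sum_{\bar x,\bar z\in\Omega^q}\left|\Prob(\bar x^{v_S}=\bar z)-\Prob(\bar x^{v_S^*}=\bar z)\right|.\]
Then $v_S$ and $v_S^*$ fix $S$ pointwise, the law of $v_S^*$ is invariant under conjugation by $\Sym(\Omega\setminus S)$, and
\[\E_S\,\Delta(S)\le n^{4q}\left(2(m/m')^{j/2}+n^{-10j}\right).\]
\end{lem}
\begin{proof}
Only the last assertion needs proof. For $\bar x',\bar z'\in\Omega^q$, let $\varphi(S)$ be the probability that $u_{S'}$ takes $\bar x'$ to $\bar z'$, for a uniform $S'\supseteq S$. Then $\Prob(\bar x^{v_S}=\bar z)$ is the sum over $\bar x',\bar z'$ of
\begin{equation}\label{eq:term}
\E_b\,1[\bar x^b=\bar x',\ \bar z^b=\bar z']\;\varphi(S^b).
\end{equation}
On the constituent with partition $(n-l,l)$, the averaging operator from functions on $i$-sets to functions on $(i-1)$-sets has squared singular value
\[\frac{(i-l)(n-i+1-l)}{i(n-i+1)}\le\left(1-\frac1i\right)^l.\]
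Let $\varphi_1$ be the projection of $\varphi$ to the constituents with $l\le j$, and let $\varphi_2=\varphi-\varphi_1$. Then $\E\varphi_1^2\le1$ and $\E\varphi_2^2\le(m/m')^j$.

The function $b\mapsto\varphi_1(S^b)$ has degree at most $j$. By \eqref{eq:fool}, its contribution to \eqref{eq:term} changes by at most $n^{-10j}$ when $b$ is made uniform. For either law of $b$, the contribution of $\varphi_2$ has absolute value at most $(m/m')^{j/2}$ on average over $S$. Now sum over $\bar x,\bar z,\bar x',\bar z'$.
\end{proof}

A first application improves the measure $\nu$ itself.

\begin{lem}\label{lem:polylog}
Let $0<c<1$. If $|X|\ge\exp(n^c)$ and $X^2$ has large supports, then $X^{n^{O_c(1)}}$ supports a $\lceil(\log n)^4\rceil$-uniform measure.
\end{lem}
\begin{proof}
Let $\nu$ be symmetric and $k$-uniform, where $100/c\le k\le(\log n)^4$. Put $q=\lfloor ck/100\rfloor$. Let $\mu$ be the average of $\nu$, the uniform measure on $X$, and the point mass at $e$. We claim that the norm of $\mu$ on $\Ha_i$ is bounded away from $1$ for $1\le i\le k+q$.

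Granting this, a convolution power of $\mu$ of order $O(k\log n)$ is $(k+q)$-uniform. We start from Lemma \ref{lem:walk} and repeat this step $O_c(\log\log n)$ times. The repetitions multiply lengths by $\exp(O_c((\log\log n)^2))\le n$, and the lemma follows.

The claim is clear for $i\le k$, and all eigenvalues of $\mu$ are at least $-1/3$. If the claim fails, then along a sequence of values of $n$ there are $m\le k$ and $f\in\Ha_{m+q}$ of norm $1$ with $\E_{g\sim\mu}\|gf-f\|^2=o(1)$.

Apply Lemma \ref{lem:smooth} with $j=\lfloor k/2\rfloor$, $m'=\lfloor n^{c/2}\rfloor$ and $u_{S'}=g(g')^{-1}$. Here $g$ is uniform in $X$, and $g'$ is uniform among the other elements of $X$ that agree with $g$ on $S'$. If there are none, let $g'=g$; this has probability at most $n^{m'}/|X|=o(1)$. Note that $g'$ is also uniform in $X$. The lemma gives $\E_S\Delta(S)=o(1)$.

Let $\bar s\in\Omega^{(m)}$ be uniform, with underlying set $S$, and put $f_{\bar s}=f(\bar s,\cdot)\in\Ha_q(\Omega\setminus S)$. Follow a uniform tuple $(\bar s,\bar x)$ through the four factors of $v_S=bg(g')^{-1}b^{-1}$. At each of the four steps, the tuple at one end is uniform and independent of the factor used. The triangle inequality therefore gives
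\begin{equation}\label{eq:almost}
\E\|v_Sf_{\bar s}-f_{\bar s}\|^2=o(1).
\end{equation}
The function $\bar s\mapsto\|f_{\bar s}\|$ is almost invariant under $\nu$, which is $m$-uniform. So $\|f_{\bar s}\|\ge1/2$ and $\Delta(S)=o(1)$ for all but a proportion $o(1)$ of the tuples $\bar s$. With probability $1-o(1)$, $v_S^*$ moves more than $n/4$ points. By Theorem \ref{thm:Roi}, the norm of its law on $\Ha_q(\Omega\setminus S)$ is bounded away from $1$. This contradicts \eqref{eq:almost}.
\end{proof}

Let $|\Gamma|=N$. We say that a random $v\in\Sym(\Gamma)$ {\em scatters} if, for all $x\ne z$ and $x'\ne z'$ in $\Gamma$ with $\{x,z\}\ne\{x',z'\}$,
\[\begin{gathered}
\Prob(x^v=x)\le\frac1{100},\qquad\frac1{2N}\le\Prob(x^v=z)\le\frac2N,\\
\Prob(x^v=z,\ (x')^v=z')\le\frac2{N^2}.
\end{gathered}\]

\begin{lem}\label{lem:good}
There is an absolute constant $r$ with the following property. Fix $\varepsilon>0$. Let $A$ be symmetric, with $|A|=n^h$, and suppose that $A$ supports a $\lceil(\log n)^4\rceil$-uniform measure and that $A^2$ has large supports. Let $m\le(1-\varepsilon)h$ and $N=n-m$. Then $N\ge n/4$, and all but a proportion $o(1)$ of the $m$-sets $S$ satisfy the following.
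\begin{enumerate}
\item[(a)] Some random element of $(A^r)_{(S)}$ scatters on $\Omega\setminus S$.
\item[(b)] If $N$ is even, there are $y_1,\dots,y_r\in(A^4)_{(S)}$ such that at most $25$ orbits of $\langle y_1,\dots,y_r\rangle$ cover all but $N/50$ points of $\Omega\setminus S$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $m'=\lceil h\rceil-1$. By \eqref{eq:os}, each $m'$-set $S'$ is fixed pointwise by some $u_{S'}\ne e$ in $A^2$. This element moves more than $n/4$ points, so $N\ge n/4$. Let $u'_{S'}$ be a product of $\lfloor n/12\rfloor$ disjoint transpositions, each inside a cycle of $u_{S'}$.

Apply Lemma \ref{lem:smooth} to both families, with $q=4\lceil\log n\rceil$ and $j=\lceil(\log n)^3\rceil$. Using the same $b$ and $S'$ for both, we obtain $v_S\in A^4$ and an involution $v_S'$ whose transpositions lie inside cycles of $v_S$. Since $h$ is large, $m/m'\le1-\varepsilon/2$. So almost all $S$ have $\Delta(S)\le n^{-20q}$ for both families. Fix such an $S$.

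(a) A product of $20$ independent copies of $v_S^*$ has a conjugation-invariant law. It fixes a given point of $\Omega\setminus S$ with probability at most $(3/4)^{20}+1/N$. So it satisfies the three conditions with room to spare, and the product of $20$ copies of $v_S$ satisfies them too.

(b) Let $(y_i,y_i')$, $1\le i\le r$, be independent copies of $(v_S,v_S')$. Complete each $y_i'$ uniformly at random to a perfect matching of $\Omega\setminus S$. Let $P$ be the average of the adjacency matrices, and let $\ell=\lceil\log N\rceil$. Were $b$ uniform, the matchings would be uniform, and Theorem \ref{thm:Fri} would give $\E\tr P^{2\ell}\le1+N^{-20}$ for $r$ large.

The probability that the completion of $y_i'$ contains at most $2\ell$ given edges depends only on the images under $y_i'$ of their endpoints. Expanding the trace over closed walks, we see that in fact
\[\E\tr P^{2\ell}\le1+N^{-20}+rN^{2\ell}n^{-20q}\le1+2N^{-20}.\]
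So, with probability $1-o(1)$, $P$ has norm at most $1/100$ on vectors with sum zero.

Each $y_i'$ moves a given point of $\Omega\setminus S$ with probability at least $1/7$. Call a point {\em active} if at least $r/10$ of the $y_i'$ move it. If $r$ is large, then with probability at least $1/2$ all but $N/100$ points are active. Fix an outcome with both properties.

The orbits of $\langle y_1,\dots,y_r\rangle$ on $\Omega\setminus S$ in which most points are not active cover at most $N/50$ points. Any other orbit $O$ satisfies
\[\frac{|O|}{20}\le\sum_{x,z\in O}P(x,z)\le\frac{|O|^2}{N}+\frac{|O|}{100},\]
and so $|O|\ge N/25$.
\end{proof}

\subsection{Splitting}
We next show that a large, slowly growing set with a scattering element takes a typical long tuple to many places.

\begin{lem}\label{lem:entropy}
For every $\varepsilon>0$ there is a constant $D\geq2$ such that the following holds for $N=|\Gamma|$ large. Let $K\subseteq\Sym(\Gamma)$ be symmetric, with $|K|\ge N^{Dp}$ for some $p\ge1$. Suppose that some random $v\in K$ scatters, and that distinct elements of $K$ differ on more than $N/4$ points. Then either $|K^3|\ge|K|^{3/2}$, or
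\[\E_{\bar z\in\Gamma^p}\log|\bar z^{K^D}|\ge(1-\varepsilon)\,p\log N.\]
\end{lem}
\begin{proof}
Let $\varepsilon_1>0$ be small in terms of $\varepsilon$. Let $g\in K$ and $x_1,x_2,\dots\in\Gamma$ be uniform and independent. The numbers
\[a_i=H(x_{i+1}^g\mid x_1,\dots,x_{i+1},x_1^g,\dots,x_i^g)\]
are non-increasing and lie in $[0,\log N]$. So there is an $l\le p/\varepsilon_1$ with $a_l-a_{l+p}\le\varepsilon_1\log N$. Let $W=(x_i,x_i^g)_{i\le l}$, and let $L(x,z)=\Prob(x^g=z\mid W)$. This is a random doubly stochastic matrix. Call $(x,z)$ {\em heavy} if $L(x,z)>N^{-1/3}$. Below, $(g_i,W_i,L_i)$ and $v_i$ denote independent copies of $(g,W,L)$ and $v$.

\smallskip
{\em Case 1: for uniform $x$, the pair $(x,x^g)$ is heavy with probability at least $0.99$.} We try to recover $g_1$ from $v$, $W_1$, $W_2$ and the product $g^*=g_1vg_2$. Call $y$ a {\em candidate} for $x$ if $y^v\ne y$, the pair $(x,y)$ is heavy for $L_1$, and $(y^v,x^{g^*})$ is heavy for $L_2$. For uniform $x$, the point $x^{g_1}$ is a candidate with probability at least $0.97$.

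Let us bound the expected number of $x$ for which both $x^{g_1}$ and another point $y$ are candidates. Fix everything except $v$. There are $N^2$ choices for $x$ and $x^{g_1v}$, and then at most $N^{1/3}$ choices for each of $y$ and $y^v$. Each choice prescribes two arrows of $v$. It has probability at most $2/N^2$, unless the arrows are opposite. There are at most $N^{4/3}$ choices with opposite arrows, each of probability at most $2/N$. So the expected number is $O(N^{2/3})$.

Hence, with probability at least $1/2$, the point $x^{g_1}$ is the only candidate for at least $9N/10$ points $x$. Guess a candidate for each $x$. Then $g_1$ is the only element of $K$ that differs from the guess on at most $N/10$ points, and we recover $g_1$ and $g_2$. Fixing $v$ and the sample points in $W_1,W_2$ suitably, we obtain $N^{2l}|K^3|\ge|K|^2/2$. This gives $|K^3|\ge|K|^{3/2}$ if $D\ge5/\varepsilon_1$.

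\smallskip
{\em Case 2: otherwise.} Let $L^\circ$ be $L$ with its heavy entries replaced by $0$. Then $\|L^\circ\|_{HS}^2\le N^{2/3}$, and the entries of $L^\circ$ have expected sum at least $N/100$. Let $v^\circ$ be the permutation matrix of $v$ with its diagonal replaced by $0$. For fixed non-negative matrices $B,B'$ with row and column sums at most $1$,
\[\E\|Bv^\circ B'\|_{HS}^2\le\frac2N\|B\|_{HS}^2\|B'\|_{HS}^2+4.\]
Indeed, expand the left side over pairs of arrows of $v$. Equal arrows give the first term, opposite arrows give at most $2$, and the remaining pairs give at most $2$. Applying this twice, we get $\E\|L_1^\circ v_2^\circ L_2^\circ v_3^\circ L_3^\circ\|_{HS}^2\le9$.

Consequently each row of $v_1^\circ L_1^\circ v_2^\circ L_2^\circ v_3^\circ L_3^\circ$ has expected sum of squares at most $18/N$. Its expected sum is at least $2\kappa$, where $2\kappa=300^{-3}$. So its entries of size at most $18/(\kappa N)$ have expected sum at least $\kappa$. It follows that $Q=v_1L_1v_2L_2v_3L_3$ is a sum $Q'+Q''$ of non-negative matrices, where the entries of $Q'$ are $O(1/N)$ and each row of $Q''$ has expected sum at most $1-\kappa$.

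Choose $s$ with $(1-\kappa)^s\le\varepsilon/3$. Let $g^*\in K^{6s}$ be a product of $s$ independent copies of $v_1g_1v_2g_2v_3g_3$, and let $\mathcal W$ consist of all the $v_i$ and $W_i$ involved. Given $\mathcal W$, the transition matrix of $g^*$ on points is a product $Q_1\cdots Q_s$ of independent copies of $Q$. It differs from $Q_1''\cdots Q_s''$ by a non-negative matrix with entries $O(s/N)$. By concavity of entropy, for uniform $z\in\Gamma$,
\begin{equation}\label{eq:onept}
H(z^{g^*}\mid z,\mathcal W)\ge(1-\varepsilon/3)\log N-O_s(1).
\end{equation}

Now let $z_1,\dots,z_p$ be uniform and independent. Let $\mathbf z_i$ be the whole trajectory of $z_i$ under the successive factors of $g^*$. Given $\mathcal W$, the points enter each factor uniformly and independently of that factor. By the chain rule,
\[H(\mathbf z_{i+1}\mid\mathbf z_1,\dots,\mathbf z_i,\mathcal W)=\log N+3s\,a_{l+i}.\]
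So, given $\mathcal W$, the mutual information between $\mathbf z_{i+1}$ and the earlier trajectories is at most $3s\varepsilon_1\log N$. The same bound holds if we keep only the endpoints of the trajectories. With \eqref{eq:onept} and $\varepsilon_1=\varepsilon/(9s)$, this gives
\[H(\bar z^{g^*}\mid\bar z)\ge(1-\varepsilon)\,p\log N.\]
The second alternative follows if $D\ge6s$.
\end{proof}

The second alternative then holds for uniform $\bar z\in\Gamma^{(p)}$ as well, because replacing repeated entries by new points cannot reduce the number of images.

\subsection{Growth}
\begin{proof}[Proof of Proposition \ref{prop:large}]
Assume that $X^2$ has large supports. By Lemma \ref{lem:polylog}, some $A_0=X^{n^{O_c(1)}}$ supports a $\lceil(\log n)^4\rceil$-uniform measure. Let $r$ be as in Lemma \ref{lem:good}, and put $\varepsilon=c/(100r)$. We will find a constant $C_1=C_1(c)$ such that, for every power $A\supseteq A_0$ of $X$,
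\begin{equation}\label{eq:growth}
A^{C_1}\text{ has large supports}\quad\Longrightarrow\quad|A^{C_1}|\ge|A|^{1+\varepsilon}.
\end{equation}
The conclusion of \eqref{eq:growth} can hold only $O_c(\log n)$ times in succession, so this will prove the proposition. Below, $C_1$ is taken larger than all the bounded exponents that occur.

Write $|A|=n^h$, so that $h\ge n^c/\log n$. We may assume that $|A^{C_1}|<|A|^2$. Let $D$ be as in Lemma \ref{lem:entropy}, and let $p=\lfloor\varepsilon h/D\rfloor$.

Let $S$ be a set of size at most $(1-\varepsilon)h$ that satisfies Lemma \ref{lem:good}(a). By \eqref{eq:os}, $K=(A^r)_{(S)}$ has at least $n^{\varepsilon h}$ elements. Apply Lemma \ref{lem:entropy} to $K,K^3,K^9,\dots$ acting on $\Omega\setminus S$. The first alternative can hold only $O(\log(1/\varepsilon))$ times in a row. Hence, for some $C_2=C_2(c)$ and uniform $\bar z\in(\Omega\setminus S)^{(p)}$,
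\[\E\log\left|\bar z^{(A^{C_2})_{(S)}}\right|\ge(1-\varepsilon)\,p\log(n/4).\]

Let $m$ be the largest multiple of $p$ with $m+1\le(1-\varepsilon)h$. Then $m\ge(1-2\varepsilon)h$ and $m/p=O_c(1)$. Put $B=A^{C_2m/p}$. Cut a uniform $\bar s\in\Omega^{(m)}$ into pieces of length $p$. By \eqref{eq:chain} and Lemma \ref{lem:good}(a),
\[\E\log|\bar s^B|\ge(1-\varepsilon-o(1))\,m\log n.\]
If $n-m$ is odd, append a random point to $\bar s$ and increase $m$ by $1$. Since $\log|\bar s^B|\le m\log n$ always, there is an $\bar s$ such that
\begin{equation}\label{eq:bigorbit}
|\bar s^B|\ge n^{(1-2\varepsilon)m}
\end{equation}
and such that its underlying set $S$ satisfies Lemma \ref{lem:good}(b). Let $y_1,\dots,y_r$ be as there, and mark one point in each of the at most $25$ orbits.

Let $m_0=\lfloor m/4\rfloor$. Then $m_0\le3n/16$ and $m_0!\ge n^{cm/5}$. By \eqref{eq:bigorbit} and the pigeonhole principle, at least $m_0!\,n^{-2\varepsilon m}$ tuples in $\bar s^B$ differ only in the order of their first $m_0$ entries. So at least that many elements $b\in B^2$ permute the first $m_0$ entries of $\bar s$ and fix the others.

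For each such $b$, the conjugates $b^{-1}y_ib$ lie in $(B^4A^4)_{(S)}$. Suppose that $b$ and $b'$ give the same $r$ conjugates and the same images of the marked points. Then $b'b^{-1}$ commutes with every $y_i$ and fixes the marked points, so it fixes their orbits pointwise. It thus moves at most $m_0+n/50<n/4$ points, and must be the identity. Therefore
\[|(B^4A^4)_{(S)}|^r\ge m_0!\,n^{-2\varepsilon m-25}\ge n^{cm/6}\ge n^{16r\varepsilon m}.\]
By \eqref{eq:os} and \eqref{eq:bigorbit}, $|B^5A^4|\ge n^{(1+14\varepsilon)m}\ge|A|^{1+\varepsilon}$. This proves \eqref{eq:growth}.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}
We first put the three previous sections together.

\begin{proof}[Proof of Theorem \ref{thm:diam}]
We may assume that $X$ is symmetric and, by increasing $C$, that $n$ is large. Suppose that $X^{n^{C'}}$ has large supports, where $C'$ is a large absolute constant. Apply Proposition \ref{prop:order} with the $\eta$ of Proposition \ref{prop:fixed}. If its first alternative holds, apply Proposition \ref{prop:fixed} to the resulting power of $X$. In either case, some $X^{n^{O(1)}}$ has at least $\exp(n^c)$ elements, for an absolute $c>0$. If $C'$ is large enough, this contradicts Proposition \ref{prop:large}.

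So $X^{n^{C'}}$ contains an element $g\ne e$ moving at most $n/4$ points. By Theorem \ref{thm:BBS}, $\diam(G,X)=O(n^{C'+8})$.
\end{proof}

\begin{center}
* * *
\end{center}

It remains to build the law. We need two familiar operations on words (cf.\ \cite{KT16}).

\begin{lem}\label{lem:words}
Let $v,w\in F_2$ be non-trivial.
\begin{enumerate}
\item[(a)] Some non-trivial word of length at most $4(|v|+|w|)$ vanishes wherever $v$ or $w$ does.
\item[(b)] Some non-trivial word of length at most $3|v||w|$ vanishes at $(g,h)$ whenever $v(g,h)$ lies in a normal subgroup of $\langle g,h\rangle$ for which $w$ is a law.
\end{enumerate}
\end{lem}
\begin{proof}
The centralizer of a non-trivial element of $F_2$ is cyclic and malnormal. So $v$ fails to commute with $z^{-1}wz$ for some $z\in\{e,\mathsf a,\mathsf b\}$, and their commutator proves (a). Likewise, $v$ and $z^{-1}vz$ fail to commute for some $z\in\{\mathsf a,\mathsf b\}$. They then freely generate a free group, and $w(v,z^{-1}vz)$ proves (b).
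\end{proof}

By repeated use of (a), we can {\em combine} non-trivial words $w_1,\dots,w_m$ into a non-trivial word that vanishes wherever one of them does. A balanced binary tree gives length at most $(2m)^3\max_j|w_j|$. Combining $w_1$ with the combination of $w_2,\dots,w_m$, and so on, gives length at most
\begin{equation}\label{eq:comb}
\sum_{j=1}^m4^j|w_j|.
\end{equation}

\begin{prop}\label{prop:prim}
There is an absolute constant $C$ such that, for every $m\ge2$, some non-trivial word $v$ with $|v|\le m^C$ has the following property. Let $G=\langle g,h\rangle$ be primitive of degree $d\le m$. Then either $v(g,h)=e$, or $d>128$ and $G$ is isomorphic to a subgroup of $\Sym(\lfloor2\sqrt d\rfloor)$.
\end{prop}
\begin{proof}
Let $C_0\ge128$ be an integer for which Theorem \ref{thm:diam} holds. The words $\mathsf a^\ell$, $1\le\ell\le m^{C_0}$, take care of all pairs in which the order of $g$ is at most $d^{C_0}$. Suppose from now on that the order $o$ of $g$ is larger. In particular, $d>128$.

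We claim that some non-identity power of $g$ moves fewer than $d/3$ points. The argument is that of \cite{BS87}. If $p^i>1$ is the exact power of a prime $p$ dividing $o$, then $g^{o/p}$ moves precisely the points whose cycle length is divisible by $p^i$. If there were at least $d/3$ such points for every $p$, then summing the logarithm of the cycle length over all points would give $(d/3)\log o\le d\log d$. This is false.

So $G$ is one of the groups in Theorem \ref{thm:LS}. Write $G\le\Sym(m_1)\wr\Sym(r)$ and $d=\binom{m_1}{k}^r$. Then $G$ embeds in $\Sym(m_1r)$, and $m_1r\le2\sqrt d$ unless $G$ is $\Alt(d)$ or $\Sym(d)$.

In that last case, $\diam(G,\{g,h\})\le m^{C_0}$ by Theorem \ref{thm:diam}. The lazy random walk on $G$ therefore has spectral gap $\gg m^{-2C_0}$ \cite[Cor.~1]{DSC93}. So a lazy random word of a suitable length $m^{O(1)}$, evaluated at $(g,h)$, takes each value with probability at least $1/(2|G|)$. It is a $d$-cycle or a $(d-1)$-cycle with probability at least $1/(2m)$.

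There are at most $m(m!)^2$ pairs $(g,h)$ to consider. By the union bound, there is a list of $10m^3$ words of length $m^{O(1)}$ such that, for each pair, some word $w$ in the list evaluates to such a cycle. That $w$ is non-trivial, and $w^\ell$ vanishes at $(g,h)$ for some $1\le\ell\le m$. Let $v$ combine all the words $\mathsf a^\ell$ above and all the non-trivial words $w^\ell$ with $w$ in the list and $\ell\le m$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $C$ be as in Proposition \ref{prop:prim}, and let $K=\max(3C,28)$. We prove that $\alpha(n)\le n^K$ by induction on $n$. Clearly $\alpha(1)=1$. Let $n\ge2$.

For $1\le j\le\log_2n$, we construct a non-trivial word $v_j$ that vanishes at every pair generating a primitive group of degree at most $2^{j+1}$. If $j\le6$, take the word given by Proposition \ref{prop:prim} for $m=2^{j+1}$. If $j\ge7$, combine that word with a shortest law for $\Sym(\lfloor2^{(j+3)/2}\rfloor)$. Here $(j+3)/2\le5j/7$, so the inductive hypothesis applies. In both cases,
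\[|v_j|\le8\cdot2^{5Kj/7}.\]
Let $w_j$ be obtained by Lemma \ref{lem:words}(b) from $v_j$ and a shortest law for $\Sym(\lfloor n/2^j\rfloor)$. By the inductive hypothesis,
\[|w_j|\le24\cdot2^{-2Kj/7}\,n^K.\]
Combine the words $w_j$ as in \eqref{eq:comb}. We obtain a non-trivial word $w$ with
\[|w|\le24\,n^K\sum_{j\ge1}4^j\,2^{-2Kj/7}\le\frac{24}{63}\,n^K.\]

To see that $w$ is a law for $\Sym(n)$, we may treat each orbit separately. So let $G=\langle g,h\rangle$ be transitive of degree between $2$ and $n$. Choose a system of maximal proper blocks; these are single points if $G$ is primitive. Let $j\geq1$ be such that the number of blocks lies in $[2^j,2^{j+1})$.

The action on the blocks is primitive, so $v_j(g,h)$ lies in its kernel. The kernel embeds in a direct power of $\Sym(\lfloor n/2^j\rfloor)$. Hence $w_j(g,h)=e$, and so $w(g,h)=e$.
\end{proof}

\end{document}
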